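\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\len}{lh}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Add}{Add}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cat}{{}^\frown}
\newcommand{\res}{\upharpoonright}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[GCH and the failure of (weak) diamond]{(Weak) diamond can fail at the least inaccessible cardinal under GCH}
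\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E35, 03E55}
\keywords{Diamond, weak diamond, GCH, inaccessible cardinal, supercompact Magidor forcing}

\begin{document}
\begin{abstract}
From an inaccessible limit of supercompact cardinals we obtain a model of GCH in which weak diamond, and therefore diamond, fails at the least inaccessible cardinal. This strengthens the conclusion of a theorem of Golshani and answers questions of Gitik and Shelah, of Golshani, and of Garti and Shelah.
\end{abstract}
\maketitle

\section{Introduction}
We show that the generalized continuum hypothesis implies neither Jensen's diamond \cite{jensen} nor the weak diamond of Devlin and Shelah \cite{ds} at an inaccessible cardinal.

Let $\kappa$ be regular and uncountable. The principle $\Diamond_\kappa$ says that there are sets $S_\alpha\subseteq\alpha$, for $\alpha<\kappa$, such that each $X\subseteq\kappa$ satisfies $X\cap\alpha=S_\alpha$ for stationarily many $\alpha$. Its consequence $\Phi_\kappa$ says that each colouring $c:2^{<\kappa}\to2$ admits some $g\in2^\kappa$ such that each $f\in 2^\kappa$ satisfies $c(f\res\alpha)=g(\alpha)$ for stationarily many $\alpha$.

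Under GCH, weak diamond holds at every successor cardinal \cite{ds}, and diamond holds at every successor cardinal above $\aleph_1$ \cite{shelah}. At an inaccessible cardinal, Woodin used Radin forcing to make diamond fail, and Ben-Neria, Garti and Hayut \cite{bgh} did the same for weak diamond. Golshani \cite{golshani} obtained the failure of $\Phi_\kappa$ at the least inaccessible, starting from a $(\kappa+3)$-strong cardinal. Later work made the failure of diamond compatible with reflection principles \cite{bn,bz1}, and Ben-Neria and Zhang \cite{bz2} found a second method, based on Gitik's overlapping extenders \cite{gitik}.

GCH fails in all of these models. Indeed, by a result of Cummings and Magidor reported in \cite{bz2}, Radin forcing over a model of GCH yields $\Diamond_\kappa$ whenever it keeps $\kappa$ regular. Under GCH, diamond was known to fail only on suitable stationary subsets of an inaccessible \cite{shelah587}. Whether it can fail outright was asked by Gitik and Shelah \cite[Problem 6]{gs}, and this is one of the two main problems listed in \cite{bz2}. Garti and Shelah \cite[Questions 1.2 and 1.4]{garti} ask it for both principles, and Golshani \cite{golshani} asks it for the least inaccessible. The following theorem answers all of these questions.

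\begin{theorem}\label{main}
Assume GCH, and let $\kappa$ be the least inaccessible limit of supercompact cardinals. Then there is a generic extension in which the following hold.
\begin{enumerate}
\item GCH holds and $\kappa$ is the least inaccessible cardinal.
\item There is $c:2^{<\kappa}\to P(\kappa)$ such that, for every sequence $\langle S_\alpha\subseteq\alpha\mid\alpha<\kappa\rangle$, some $f\in2^\kappa$ satisfies $c(f\res\alpha)=S_\alpha$ for club many $\alpha$.
\end{enumerate}
In particular $\Phi_\kappa$ and $\Diamond_\kappa$ fail there.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By the results above, the least inaccessible is the first place where $\Phi$ could fail under GCH.
\item Assuming GCH in the ground model costs nothing, since it can be forced while preserving supercompactness and inaccessibility \cite{menas}. Our large cardinal hypothesis is much stronger than that of \cite{golshani}, and we do not claim that it is optimal.
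\end{enumerate}
\end{remark}

In Section \ref{sec:forcing} we define a forcing with $\kappa$ many overlapping levels. It is modelled on that of \cite{bz2,gitik}, with supercompactness measures in the manner of Magidor \cite{magidor} in place of extenders, and with collapses guided by generic filters as in \cite{cummings,fw}. This forcing makes $\kappa$ singular. In Section \ref{sec:model} we pass to an intermediate model $W$ in which the collapses are masked by generic prefixes. Every proper initial segment of the generic sequence can be recovered in $W$, but $\kappa$ stays regular. Intermediate models of supercompact Prikry and Radin extensions have been used before \cite{magidor,fw,ghk}, as has fusion with nonstationary supports \cite{fm}; the masking is the new ingredient. In Section \ref{sec:weak} we show that $\Phi_\kappa$ fails in $W$, adapting from \cite{bgh} the idea of coding local names into a single subset of $\kappa$.

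\section{Supercompact Magidor forcing with interleaved collapses}\label{sec:forcing}
Let $V$ and $\kappa$ be as in Theorem \ref{main}. Put $\mu_0=\omega$ and $\kappa_0=\aleph_3$. For $0<i<\kappa$ let $\mu_i=\sup_{j<i}\kappa_j$, and let $\kappa_i$ be the least supercompact above $\mu_i$. Thus $i\le\mu_i<\kappa_i<\kappa$. By the minimality of $\kappa$, $\mu_k$ is singular for every limit $k<\kappa$.

Successor cardinals are computed in $V$ unless we say otherwise. For sets of ordinals $x,X,b$ we use the following notation.
\begin{itemize}
\item $\rho_x$ is the order type of $x$, and $e_x:\rho_x\to x$ is its increasing enumeration.
\item $\pi_x(\eta)=e_x^{-1}(\eta)$ if $\eta\in x$, and $\pi_x(\eta)=0$ otherwise.
\item $b^x=e_x^{-1}[b]$, and $(b)_\eta=\{\xi\mid\langle\eta,\xi\rangle\in b\}$, using G\"odel pairing.
\item $\Col(x,X)$ is the set of sequences of length less than $\rho_x^{++}$ with entries in $X$, ordered by end extension.
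\end{itemize}
Maps on ordinals are applied to sets, sequences and conditions in the natural way.

\subsection{Measure systems}
For $0<i<\kappa$ we shall choose a set $R_i$ of inaccessibles in the interval $(\mu_i,\kappa_i)$. Let $\Omega_i$ consist of those $x\subseteq\kappa$ such that $\rho_x\in R_i$, $\mu_i^+\subseteq x$, and $x$ is closed under pairing and its two projections. Let also $R_0=\Omega_0=\{\omega\}$ and $R_\kappa=\Omega_\kappa=\{\kappa\}$.

If $0<i<\kappa$ and $x\in\Omega_i$, then $e_x$ commutes with pairing and fixes $\mu_i^+$ pointwise. Hence it maps $\Omega_j\cap P(\rho_x)$ onto $\Omega_j\cap P(x)$ for $j<i$, and
\begin{equation}\label{eq:sections}
(b^x)_\eta=((b)_\eta)^x\qquad\text{for }\eta<\mu_i^+.
\end{equation}

Each $\rho\in R_k$ will carry a $k$-system in the sense of the next definition. For $X\in\Omega_k$ we move the system on $\rho_X$ to $X$ by $e_X$, and write the result as $\langle U_i^X,K_i^X\mid 0<i<k\rangle$.

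\begin{definition}\label{def:system}
Suppose that $R_j$ and the systems on its members are given for $0<j<k$. A \emph{$k$-system} on an inaccessible $\rho$ is a sequence $\langle U_i,K_i\mid0<i<k\rangle$ with the following properties.
\begin{enumerate}
\item $U_i$ is a normal fine $\kappa_i$-complete ultrafilter on $P_{\kappa_i}(\rho)$ which concentrates on $\Omega_i$.
\item $K_i$ is a set of functions $H$ with $\dom H\in U_i$, $\dom H\subseteq\Omega_i$ and $H(y)\in\Col(y,\rho)$. It is closed under restriction to sets in $U_i$.
\item If $D_y$ is dense in $\Col(y,\rho)$ for each $y$, then some $H\in K_i$ has $H(y)\in D_y$ for all $y\in\dom H$.
\item Suppose $H_s\in K_i$ for each sequence $s$ from $\rho$ of length at most $\mu_i$. Then there is $H\in K_i$ such that $y\in\dom H_s$ and $H_s(y)\subseteq H(y)$ whenever $y\in\dom H$ and $\ran s\subseteq y$.
\item Let $i<j<k$. If $H\in K_i$, then $H\res P(y)\in K_i^y$ for $U_j$-almost all $y$. Conversely, if $H_y\in K_i^y$ for $U_j$-almost all $y$, then some $H\in K_i$ has $H\res P(y)=H_y$ for $U_j$-almost all $y$.
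\end{enumerate}
\end{definition}

We say that $H'$ \emph{strengthens} $H$ if $\dom H'\subseteq\dom H$ and $H(y)\subseteq H'(y)$ for all $y\in\dom H'$. By (4), any $\mu_i$ members of $K_i$ have a common strengthening in $K_i$. We call the function $H$ of (4) a \emph{diagonal bound}. By normality and completeness, a function which assigns to $y$ a sequence from $y$ of length at most $\mu_i$ is constant $U_i$-almost everywhere. Both facts will be applied to objects that are coded by such sequences.

\begin{lemma}
The sets $R_k$ and the systems on their members can be chosen for all $0<k\le\kappa$.
\end{lemma}
\begin{proof}
We proceed by recursion on $k<\kappa$. Suppose we have dealt with all $i<k$ and have a $k$-system $S=\langle U_i^\kappa,K_i^\kappa\mid0<i<k\rangle$ on $\kappa$. Nothing needs to be done to maintain this at limit stages.

Let $L:\kappa_k\to V_{\kappa_k}$ be a Laver function \cite{laver}. Put $\rho$ into $R_k$, with the system $S'$, if there is $\nu\in(\mu_k,\kappa_k)$ such that $L[\nu]\subseteq V_\nu$, $L(\nu)=(\rho,S')$, $\rho>\nu$ is inaccessible and $S'$ is a $k$-system on $\rho$. Different $\nu$ give different $\rho$, so this is unambiguous.

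By the defining property of $L$, there is $j:V\to N$ with critical point $\kappa_k$ such that $j(\kappa_k)>\kappa^+$, ${}^{\kappa^+}N\subseteq N$ and $j(L)(\kappa_k)=(\kappa,S)$. As $H(\kappa^{++})\subseteq N$, the sequence $S$ is a $k$-system in $N$. So $\kappa\in j(R_k)$, and the system that $N$ attaches to $\kappa$ is $S$. Let $U_k^\kappa=\{A\subseteq P_{\kappa_k}(\kappa)\mid j[\kappa]\in j(A)\}$. Then (1) holds. For $i<k$ and $H\in K_i^\kappa$, the function $j(H)\res P(j[\kappa])$ is the image of $H$ under $e_{j[\kappa]}=j\res\kappa$. This gives both halves of (5).

In the ultrapower by $U_k^\kappa$, consider the forcing represented by $y\mapsto\Col(y,\kappa)$. In $V$ it is $\kappa^+$-closed, and the ultrapower has only $(2^\kappa)^\kappa=\kappa^+$ dense subsets of it. So there is a filter in $V$ which is generic over the ultrapower. Let $K_k^\kappa$ consist of the functions as in (2) that represent members of this filter. Clause (3) is genericity. The union of $\kappa$ members of the filter is a condition in the ultrapower, and by genericity it lies in the filter. This gives (4), by \L o\'s's theorem.
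\end{proof}

\subsection{Definition of the forcing}
\begin{definition}
Let $0<k\le\kappa$ and $X\in\Omega_k$. A condition $p\in\MM^X$ consists of a finite set $a\subseteq k$ of \emph{chosen levels} with $0\in a$, a pair $(x_i,h_i)$ for each $i\in a$, and a function $H_i$ for each $i\in k\setminus a$. Write $X_i=x_{\min(a\setminus(i+1))}$, or $X_i=X$ if no chosen level exceeds $i$. We require:
\begin{enumerate}
\item if $i\in a$, then $x_i\in\Omega_i$, $x_i\subseteq X_i$ and $h_i\in\Col(x_i,X_i)$;
\item if $i\notin a$, then $H_i\in K_i^{X_i}$ and every $y\in\dom H_i$ includes $x_{\max(a\cap i)}$.
\end{enumerate}
We let $p'\le p$ if $a'\supseteq a$ and
\begin{enumerate}
\item[(i)] for $i\in a$, $x_i'=x_i$ and $h_i'\supseteq h_i$;
\item[(ii)] for $i\in a'\setminus a$, $x_i'\in\dom H_i$ and $h'_i\supseteq H_i(x'_i)$;
\item[(iii)] for $i\notin a'$, $H_i'$ strengthens $H_i$.
\end{enumerate}
The \emph{stem} of $p$ is $\langle(x_i,h_i)\mid i\in a\rangle$, and its \emph{top level} is $\max a$. We let $\MM^\omega$ be the trivial forcing, and put $\MM=\MM^\kappa$.
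\end{definition}

\subsection{Basic properties of the forcing}
Fix $X\in\Omega_k$ with $0<k\le\kappa$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] Conditions with the same stem have a common extension with that stem. The forcing $\MM^X$ has size at most $\rho_X^+$ and is $\rho_X^+$-c.c.
\item[(b)] If $j$ is not chosen in $p$, then for $U_j^{X_j}$-almost all $y$ there is $p+y\le p$ whose stem is that of $p$ with $(y,H_j(y))$ inserted.
\item[(c)] Let $m<k$, $x\in\Omega_m$ and $x\subseteq X$. The conditions with $x_m=x$ form the product of $\MM^x$ with the poset of their parts on $[m,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take common strengthenings at each level, and note that there are only $\rho_X$ stems. For (b), let $m=\max(a\cap j)$. Almost every $y$ includes $\ran h_m$ and satisfies $H_i\res P(y)\in K_i^y$ for all $m<i<j$. Use these restrictions below $j$. Between $j$ and the next chosen level, restrict each $H_i$ to supersets of $y$. Clause (c) is immediate.
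\end{proof}

A condition with top level $m$ will be written as $\bar p\cat(x,h)\cat\vec H$, where $\bar p\in\MM^x$.

Let $G\subseteq\MM^X$ be generic. It determines $x_i\in\Omega_i$ for each $i<k$. Put $x_k=X$ and $\rho_i=\rho_{x_i}$, and let $F_i$ be the union of the $h_i$ occurring in $G$. By Lemma \ref{lem:basic}(b) and fineness, $\langle x_i\mid i\le k\rangle$ is increasing and continuous, and $F_i$ maps $\rho_i^{++}$ onto $x_{i+1}$. We write $G^m$ for the induced generic filter on $\MM^{x_m}$.

\begin{lemma}\label{lem:recover}
A condition $p$ belongs to $G$ if and only if the following hold. At each chosen level $i$, its set is the generic $x_i$ and $h_i\subseteq F_i$. At each other level, $x_i\in\dom H_i$ and $H_i(x_i)\subseteq F_i$.
\end{lemma}
\begin{proof}
Members of $G$ clearly have this property. Suppose $p$ has it. By density, take $p'\in G$ such that $a'\supseteq a$ and each $h_i'$ is at least as long as the sequence prescribed by $p$. Using Definition \ref{def:system}(3), we may also arrange two things for each $i\notin a'$. First, $\len H'_i(y)\ge\len H_i(y)$ whenever both are defined. Second, the statement ``$y\in\dom H_i$ and $H_i(y)\subseteq H_i'(y)$'' has the same truth value for all $y\in\dom H_i'$. This statement is true for $y=x_i$. So $p'\le p$.
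\end{proof}

\begin{lemma}[Amalgamation]\label{lem:amal}
Let $s$ be a stem with top level $m$, let $m<j<k$, and let $H\in K_j^X$. Suppose that $p_y$ is a condition with stem $s\cat(y,H(y))$ for almost all $y$. Then there is $p$ with stem $s$ such that the set of the $p_y$ is predense below $p$.
\end{lemma}
\begin{proof}
Write $H_i^y$ for the functions of $p_y$. As $|\MM^{x_m}|<\kappa_j$, the part of $p_y$ below $m$ is constant almost everywhere; we use it in $p$. For $m<i<j$, Definition \ref{def:system}(5) gives $H_i$ with $H_i\res P(y)=H_i^y$ for almost all $y$. Let $H_j$ be the restriction of $H$ to a measure one set on which all of this holds. For $i>j$, let $H_i$ be a diagonal bound of the $H_i^y$. Finally, shrink all domains above $m$ to supersets of $x_m$. An extension of $p$ which chooses $y$ at level $j$ extends $p_y$, and such extensions are dense below $p$.
\end{proof}

\begin{lemma}\label{lem:dich}
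Let $p$ have top level $m$, and let $\Gamma$ be a set of stems with the following property.
\begin{itemize}
\item[$(*)$] If $s$ has top level in $[m,j)$, $H\in K_j^X$, and $s\cat(y,H(y))\in\Gamma$ for almost all $y$, then $s\in\Gamma$.
\end{itemize}
Suppose that no extension of $p$ with top level $m$ has its stem in $\Gamma$. Then there is $p'\le p$, with the same stem as $p$, no extension of which has its stem in $\Gamma$.
\end{lemma}
\begin{proof}
Let $s\notin\Gamma$ have top level in $[m,j)$. For each $y$, densely many $h\in\Col(y,X)$ are such that either $s\cat(y,h)\in\Gamma$, or $s\cat(y,h')\notin\Gamma$ for all $h'\supseteq h$. Choose $H_{s,j}\in K_j^X$ with values in these dense sets. By $(*)$, we may shrink its domain so that the second alternative always holds.

Obtain $p'$ by strengthening each $H_j$, for $j>m$, to a diagonal bound of the $H_{s,j}$. Let $p''\le p'$. The part of its stem up to level $m$ is the stem of an extension of $p$ with top level $m$, so it is not in $\Gamma$. Adding the remaining pairs in increasing order of level, we never enter $\Gamma$.
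\end{proof}

\begin{lemma}\label{lem:bounded}
If $m<k$, then every subset of $\rho_m^+$ in $V[G]$ belongs to $V[G^m]$.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $\dot A$ name such a set, and let $p$ be a condition in which $m$ is chosen. Let $n\ge m$ be its top level.

For any statement $\varphi$, the stems of the conditions forcing $\varphi$ satisfy $(*)$, by Lemma \ref{lem:amal}. So by Lemmas \ref{lem:dich} and \ref{lem:basic}(a), every condition with top level $n$ has an extension with top level $n$ which decides $\varphi$.

Descending sequences of upper parts $(x_n,h)\cat\vec H$ of length at most $\rho_n^+$ have lower bounds. Running through all pairs $(\xi,\bar p)\in\rho_m^+\times\MM^{x_n}$, we find one upper part, stronger than that of $p$, with which each statement ``$\xi\in\dot A$'' is decided by densely many $\bar p$. It forces $\dot A\in V[G^n]$. If $n>m$, apply the induction hypothesis to $\MM^{x_n}$.
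\end{proof}

\section{The intermediate model $W$}\label{sec:model}
For generic $G\subseteq\MM$, the chain $\langle x_i\mid i<\kappa\rangle$ is continuous, consists of small sets, and has $i\in x_i$. By Fodor's lemma it belongs to no model in which $\kappa$ is regular. We use two auxiliary forcing notions from $V$ to keep it out of $W$.

\subsection{Definition of $W$}
\begin{definition}
A \emph{prefix} at level $i$ is a function $w$ on $R_i$ with $w(\rho)\in\Col(\rho,\kappa)$. A \emph{$k$-pad} is a sequence $r=\langle w_i\mid i<k\rangle$ of prefixes. Its \emph{shape} is the function $(i,\rho)\mapsto\len w_i(\rho)$.

A condition $q\in\PP$ is a sequence $\langle w_i^q\mid i<\kappa\rangle$ of prefixes, together with a nonstationary set of \emph{locked} levels. The other levels are \emph{free}. We let $q'\le q$ if $w_i^{q'}(\rho)\supseteq w^q_i(\rho)$ for all $i$ and $\rho$, and each locked level of $q$ is locked in $q'$ with the same prefix.

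For a $k$-pad $r$ with $k<\kappa$, let $q^r$ result from $q$ by putting $r$ on the levels below $k$ and locking them.
\end{definition}

For $0<k<\kappa$, a $k$-pad has at most $\mu_k$ entries. Let $G\times I$ be $\MM\times\PP$-generic. By density, $I$ gives prefixes $w_i$ such that $r_k=\langle w_i\mid i<k\rangle\in V$ for every $k<\kappa$. Define the \emph{masked collapses} by
\[
\bar F_i=\pi_{x_{i+1}}\circ\bigl(w_i(\rho_i)\cat e_{x_i}\cat F_i\bigr).
\]
Thus $\bar F_i$ maps $\rho_i^{++}$ onto $\rho_{i+1}$.

Given the shape $\ell$ of any $k$-pad, we try to decode maps $d^\ell_{i,j}:\rho_i\to\rho_j$, for $i\le j\le k$, from the $\rho_i$ and $\bar F_i$. Put $d^\ell_{i,i+1}(\eta)=\bar F_i(\ell(i,\rho_i)+\eta)$. At successor stages compose. At a limit stage $j$, identify the direct limit with $\rho_j$ by the order isomorphism. If some map is not increasing, or some direct limit has the wrong order type, then $d^\ell$ is undefined.

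If $\ell$ is the shape of $r_k$, then by continuity $d^\ell_{i,j}=e_{x_j}^{-1}\circ e_{x_i}$. In that case
\begin{equation}\label{eq:decode}
(d^\ell_{i,k})^{-1}[b^{x_k}]=b^{x_i}\qquad\text{for }i\le k\text{ and }b\subseteq\kappa.
\end{equation}
Let $\Lambda$ be the set of pairs $(k,\ell)$ such that $k<\kappa$, $\ell\in V$ is the shape of a $k$-pad, and $\ell(i,\rho_i)=\len w_i(\rho_i)$ for all but finitely many $i<k$.

We also want $W$ to contain the sequences $\langle b^{x_i}\mid 0<i<\kappa\rangle$, for $b\in P(\kappa)^V$, each modified on an initial segment.

\begin{definition}
A \emph{term} is a tuple $t=(j,k,\ell,z)\in V$, where $0<j\le k<\kappa$, $\ell$ is the shape of a $k$-pad and $z\subseteq\kappa_k$. Its value at $i$ is $t(i)=(d^\ell_{i,k})^{-1}[z]$ if $j\le i\le k$ and $d^\ell$ is defined, and is $\emptyset$ otherwise.

A \emph{patch} is a pair $(j,T)$, where $0<j<\kappa$ and $T$ is a finite set of terms. We call $j$ its \emph{start}. Applied to $b\subseteq\kappa$, it yields the sequence whose $i$th entry, for $0<i<\kappa$, is the symmetric difference of the sets $t(i)$ for $t\in T$ and, when $i\ge j$, of $b^{x_i}$.

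A condition $u\in\QQ$ is a partial function from $P(\kappa)$ to patches such that, for each $i<\kappa$, the set
\[
B_i(u)=\{b\in\dom u\mid u(b)\text{ has start at most }i\}
\]
has size at most $\mu_i$. The order is reverse inclusion.
\end{definition}

Let $G\times I\times J$ be $\MM\times\PP\times\QQ$-generic over $V$. For $b\in P(\kappa)^V$, let $X_b$ be the result of applying the generic patch of $b$ to $b$. Put
\[
Z=\bigl(\langle\rho_i,\bar F_i\mid i<\kappa\rangle,\ \Lambda,\ \langle X_b\mid b\in P(\kappa)^V\rangle\bigr),\qquad W=V[Z].
\]
Using a fixed bijection in $V$, we may regard $Z$ as a set of ordinals. So $W$ is a model of ZFC, and it is a generic extension of $V$ by a complete subalgebra of the Boolean completion of $\MM\times\PP\times\QQ$ \cite[Chapter 15]{jech}.

Call a name \emph{visible} if any two generic filters which lie in a common generic extension and give the same $Z$ give it the same value. Every element of $W$ is the $\xi$th element of $L[v,Z]$ for some ordinal $\xi$ and some set of ordinals $v\in V$. So every element of $W$ has a visible name. A \emph{visible statement} is one of the form $\dot\tau\in Y$, with $\dot\tau$ visible and $Y\in V$.

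\begin{remark}\label{rem:junk}
Suppose $p$ chooses $x$ at level $k$, and the $k$-pad $r'$ is obtained from $r$ by replacing every entry outside $x$ with $0$. Exchanging $r$ and $r'$ in $I$ does not affect $Z$. So $(p,q^r,u)$ and $(p,q^{r'},u)$ force the same visible statements.
\end{remark}

\subsection{Changing the generic filter}
\begin{lemma}\label{lem:twin}
Let $G\times I\times J$ be generic, and let $G^*\times I^*\in V[G\times I]$ be $\MM\times\PP$-generic over $V$. Suppose that both give the same $\rho_i$, $\bar F_i$ and $\Lambda$, and that for some $0<k<\kappa$ we have $x_i^*=x_i$ for all $i>k$. Let $u\in\QQ$, and suppose that for each $b\in\dom u$, the patch $u(b)$, applied to $b$ using $G^*\times I^*$, yields $X_b$. Then there is $J^*\ni u$ such that $G^*\times I^*\times J^*$ is generic and gives the same $Z$.
\end{lemma}
\begin{proof}
The forcing $\QQ$ is the product of its restrictions to $\dom u$ and to the complement of $\dom u$, and $u$ is an atom of the first factor. Let $\ell$ and $\ell^*$ be the shapes of the $k$-pads given by $I$ and $I^*$. Define an automorphism $\iota\in V$ of the second factor as follows. At coordinate $b$, it fixes the patches with start above $k$, and for $j\le k$ it sends $(j,T)$ to
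\[
\bigl(j,\ T\sd\{(j,k,\ell,b^{x_k})\}\sd\{(j,k,\ell^*,b^{x_k^*})\}\bigr).
\]
Let $J^*$ be generated by $u$ and the image under $\iota$ of the second factor of $J$. It is generic over $V[G\times I]$, hence over $V[G^*\times I^*]$.

Terms have the same values for both generics. By \eqref{eq:decode}, the two displayed terms have values $b^{x_i}$ and $b^{x_i^*}$ for $j\le i\le k$. So every $X_b$ is unchanged.
\end{proof}

For a stem $s$, write $(s,q,u)\Vdash^*\varphi$ if $(p,q,u)\Vdash\varphi$ for some $p$ with stem $s$. Let $k>0$ be free in $q$. Write $(q',u')\le_k(q,u)$ if $(q',u')\le(q,u)$, $q'$ agrees with $q$ below $k$, $k$ is free in $q'$, and $B_k(u')=B_k(u)$.

A \emph{$k$-triple} is a triple $(x,\bar s,r)$, where $x\in\Omega_k$, $\bar s$ is a stem of $\MM^x$ and $r$ is a $k$-pad. Its \emph{type} over $u$ is
\[
\bigl(\rho_x,\ \pi_x(\bar s),\ \pi_x(r),\ \langle b^x\mid b\in B_k(u)\rangle\bigr).
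\]
Each $\rho\in R_k$ is inaccessible and above $\mu_k$. So there are at most $\rho^+$ types with first coordinate $\rho$, and at most $\kappa_k$ types in all.

The next lemma is the reason for the masking. At a free level, $x_k$ matters only through its type.

\begin{lemma}\label{lem:sym}
Let $k>0$ be free in $q$, let $(x^*,\bar s^*,r^*)$ be a $k$-triple, and let $\varphi$ be visible. Suppose that $(q^*,u^*)\le(q^{r^*},u)$ and
\[
(\bar s^*\cat(x^*,h^*),q^*,u^*)\Vdash^*\varphi.
\]
Then there is $(q',u')\le_k(q,u)$, with $w_k^{q'}(\rho)=w_k^q(\rho)$ for all $\rho\ne\rho_{x^*}$, such that
\[
(\bar s\cat(x,\emptyset),(q')^r,u')\Vdash^*\varphi
\]
for every $k$-triple $(x,\bar s,r)$ of the same type over $u$ as $(x^*,\bar s^*,r^*)$.
\end{lemma}
\begin{proof}
Let $p^*=\bar p^*\cat(x^*,h^*)\cat\vec H^*$ witness the hypothesis. We may assume that $k$ is locked in $q^*$. Put $\rho=\rho_{x^*}$ and $w^*=w_k^{q^*}(\rho)$, and let $\ell$ be the shape of $r^*$.

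Let $q'$ agree with $q^*$ above $k$, and with $q$ on the levels up to and including $k$, except that
\[
w_k^{q'}(\rho)=w^*\cat e_{x^*}\cat h^*.
\]
Obtain $u'$ from $u^*$ as follows. Whenever $b\notin\dom u$ and $u^*(b)=(j,T)$ with $j\le k$, replace this patch by $(k+1,T\sd\{(j,k,\ell,b^{x^*})\})$. Then $(q',u')\le_k(q,u)$.

Let $(x,\bar s,r)$ have the same type, and let $\sigma:x\to x^*$ be the order isomorphism. It induces an isomorphism from $\MM^x$ to $\MM^{x^*}$. Put $p=\sigma^{-1}(\bar p^*)\cat(x,\emptyset)\cat\vec H$, where $H_j$ is the restriction of $H_j^*$ to supersets of $x\cup\ran h^*$. We show that $(p,(q')^r,u')$ forces $\varphi$.

Let $G\times I\times J$ be a generic filter containing this condition. Then $x_{k+1}\supseteq x\cup x^*\cup\ran h^*$, and
\[
w_k(\rho)=w^*\cat e_{x^*}\cat h^*\cat v
\]
for some $v\in V$. Let $v'$ be $v$ with the entries outside $x_{k+1}$ replaced by $0$. Define $G^*$ to be $\sigma[G^k]$ below $k$, to agree with $G$ from level $k+1$ on, and to have at level $k$ the set $x^*$ and the collapse
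\[
F_k^*=h^*\cat v'\cat e_x\cat F_k.
\]
The sequence $F_k^*$ is $F_k$ with a ground model sequence put in front. So $G^*$ is generic, by Lemma \ref{lem:basic}(c) applied at levels $k$ and $k+1$. It contains $p^*$ by Lemma \ref{lem:recover}. Let $I^*$ agree with $q^*$ on the levels up to and including $k$, and with $I$ above $k$. Then $G^*\times I^*$ is generic and $q^*\in I^*$.

We verify the hypotheses of Lemma \ref{lem:twin} for $u^*$. The $\rho_i$ are unchanged. The masked collapses are unchanged below $k$ because $\pi_x(r)=\pi_{x^*}(r^*)$, at $k$ by the choice of $F_k^*$, and above $k$ trivially. The lengths of the prefixes differ only at level $k$, so $\Lambda$ is unchanged.

Now consider $b\in\dom u^*$. If its patch starts above $k$, there is nothing to check. If $b\in B_k(u)$, then $b^x=b^{x^*}$, so $b^{x_i}=b^{x_i^*}$ for all $i$. In the remaining case, the term that we added has value $b^{x_i^*}$ for $j\le i\le k$, by \eqref{eq:decode}. In each case $u^*(b)$ yields $X_b$.

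Hence a generic filter containing $(p^*,q^*,u^*)$ gives the same $Z$. As $\varphi$ is visible, it holds for $G\times I\times J$.
\end{proof}

\subsection{The Prikry property for visible names}
A \emph{task} is a pair $(\dot\tau,\YY)$, where $\dot\tau$ is a visible name for an ordinal and $\YY$ is a $\kappa$-complete ideal of sets of ordinals. We shall use only two ideals: the bounded subsets of $\kappa$, and $\{\emptyset,\{1\}\}$. A condition \emph{solves} the task if it forces $\dot\tau\in Y$ for some $Y\in\YY$.

\begin{definition}
The pair $(q,u)$ is \emph{$k$-stable} for $(\dot\tau,\YY)$ if there is $Y_k\in\YY$ such that the following holds for every $k$-triple $(x,\bar s,r)$. If the task is solved by some $(p,q',u')$, where $p$ has a stem of the form $\bar s\cat(x,h)$ and $(q',u')\le(q^r,u)$, then
\[
(\bar s\cat(x,\emptyset),q^r,u)\Vdash^*\dot\tau\in Y_k.
\]
\end{definition}
Note that $k$-stability passes to extensions of $(q,u)$.

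\begin{lemma}[Fusion]\label{lem:fusion}
Let $\langle\TT_k\mid k<\kappa\rangle$ be a $\subseteq$-increasing sequence of sets of tasks, with $|\TT_k|\le\mu_k$. Every pair in $\PP\times\QQ$ has an extension whose free levels form a club $E\subseteq\kappa\setminus\{0\}$, and which is $k$-stable for every task in $\TT_k$ whenever $k\in E$.
\end{lemma}
\begin{proof}
We first treat one free level $k>0$ of a pair $(q,u)$. List, in order type at most $\kappa_k$, all pairs consisting of a type over $u$ and a task in $\TT_k$. We build a $\le_k$-descending sequence along this list. At a given step, suppose that the hypothesis in the definition of stability holds, for the current pair and the given task, at some triple of the given type. Then we apply Lemma \ref{lem:sym}. Otherwise we do nothing.

At limit steps, and at the end, we take unions. These are conditions, for the following reasons.
\begin{itemize}
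\item The sequence $w_k(\rho)$ is extended at most $\rho^+$ times, so its length stays below $\rho^{++}$.
\item If $i>k$ and $\rho\in R_i$, then the number of steps is at most $\kappa_k\le\mu_i<\rho$. So $w_i(\rho)$ stays short enough and $|B_i|\le\mu_i$.
\item A union of $\kappa_k$ nonstationary subsets of $\kappa$ is nonstationary.
\end{itemize}
The result is $k$-stable for each task in $\TT_k$. As $Y_k$ we take the union of the at most $\kappa_k$ sets used for that task.

Now build a descending sequence $\langle(q_\nu,u_\nu)\mid\nu\le\kappa\rangle$, clubs $C_\nu$ of free levels of $q_\nu$ for $\nu<\kappa$, and an increasing continuous sequence $\langle k_\nu\mid\nu<\kappa\rangle$ of nonzero levels. For non-limit $\nu$, choose $k_\nu\in\bigcap_{\xi\le\nu}C_\xi$. Let $(q_{\nu+1},u_{\nu+1})\le_{k_\nu}(q_\nu,u_\nu)$ be given by the first part of the proof. At limits take unions.

Level $i$ and the set $B_i$ change only at stages $\nu$ with $k_\nu\le i$, hence at most $\mu_i$ times. For limit $\nu<\kappa$, the level $k_\nu$ lies in $C_\xi$ for all $\xi<\nu$, so it is free in $q_\nu$. Also no $k_\nu$ is ever locked. Therefore all the unions are conditions. Finally, put $E=\{k_\nu\mid\nu<\kappa\}$ and lock every level of $q_\kappa$ outside $E$.
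\end{proof}

\begin{lemma}\label{lem:prikry}
Let $(q,u)$ and $E$ be as in the conclusion of Lemma \ref{lem:fusion}. Let $k\in E$, let $x\in\Omega_k$, and let $r$ be a $k$-pad. Then there is $\vec H$ such that, for each $(\dot\tau,\YY)\in\TT_k$ and for densely many $\bar p\in\MM^x$, the condition
\[
(\bar p\cat(x,\emptyset)\cat\vec H,\ q^r,\ u)
\]
either forces $\dot\tau\in Y_k$ or forces $\dot\tau\notin\bigcup\YY$. Here $Y_k$ witnesses $k$-stability for the task.
\end{lemma}
\begin{proof}
Fix a task in $\TT_k$. Let $\Gamma$ be the set of stems of those $p$ for which some $(p,q',u')$ with $(q',u')\le(q^r,u)$ solves the task.

\begin{claim}
$\Gamma$ has property $(*)$ of Lemma \ref{lem:dich}, with $m=k$.
\end{claim}
\begin{proof}
Let $s$ have top level in $[k,j)$. Suppose that for almost all $y$ the task is solved by $(p_y,q_y,u_y)$, where $p_y$ has stem $s\cat(y,H(y))$ and $(q_y,u_y)\le(q^r,u)$.

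Lock the levels of $q_y$ below $j$, and replace the entries outside $y$ on these levels by $0$. By Remark \ref{rem:junk}, the task is still solved. Almost every $y$ contains all entries of $q^r$ below level $j$, so we still have $q_y\le q^r$. By normality, we may now assume that $q_y\res j$ does not depend on $y$.

Let $\beta=\min(E\setminus j)$. The levels in $[j,\beta)$ are locked in $q$. So there is a single $\beta$-pad $r'$ such that
\[
(q_y,u_y)\le(q^{r'},u)\le(q^r,u)
\]
for almost all $y$. Let $Y_\beta$ witness $\beta$-stability. We claim that for these $y$,
\begin{equation}\label{eq:uniform}
(s\cat(y,H(y)),q^{r'},u)\Vdash^*\dot\tau\in Y_\beta.
\end{equation}
If $\beta=j$, this follows at once from stability. If $\beta>j$, then $(p_y+z,q_y,u_y)$ solves the task for $U_\beta^\kappa$-almost all $z$. For these $z$, stability gives
\[
(s\cat(y,H(y))\cat(z,\emptyset),q^{r'},u)\Vdash^*\dot\tau\in Y_\beta.
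\]
Extending $\emptyset$ by the values of some member of $K_\beta^\kappa$ and applying Lemma \ref{lem:amal} at level $\beta$, we get \eqref{eq:uniform}.

Lemma \ref{lem:amal} at level $j$ now yields $(s,q^{r'},u)\Vdash^*\dot\tau\in Y_\beta$. So $s\in\Gamma$.
\end{proof}

Fix also $\bar p\in\MM^x$, and let $p$ be any condition of the form $\bar p\cat(x,\emptyset)\cat\vec H_0$. Suppose some extension of $p$ with top level $k$ has its stem in $\Gamma$. Then $k$-stability and Lemma \ref{lem:basic}(a) give $\bar p'\le\bar p$ and $\vec H'$ for which the first alternative holds. Otherwise, Lemma \ref{lem:dich} gives $p'=\bar p'\cat(x,\emptyset)\cat\vec H'\le p$ such that no extension of $(p',q^r,u)$ solves the task. Then the second alternative holds.

There are fewer than $\kappa_k$ choices of the task and of $\bar p$. Let $\vec H$ strengthen all the corresponding $\vec H'$.
\end{proof}

\subsection{Cardinals in $W$}
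\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] $G^k\in W$ for every $k<\kappa$.
\item[(b)] $\kappa$ is regular in $W$.
\item[(c)] For $k<\kappa$, every subset of $\rho_k^+$ in $W$ belongs to $V[G^k]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The set $x_k$ and the shape $\ell$ of $r_k$ are in $V$. From them and the masked collapses we compute $x_i=e_{x_k}[\ran d^\ell_{i,k}]$ and $F_i$ for all $i<k$. Now apply Lemma \ref{lem:recover}.

(b) Let $\delta<\kappa$, let $\dot\tau_n$, for $n<\delta$, be visible names for ordinals below $\kappa$, and let $(p,q,u)$ be a condition. Pair each $\dot\tau_n$ with the ideal of bounded subsets of $\kappa$. Let $\TT_k$ consist of these tasks for $k\ge\delta$, and be empty for $k<\delta$. Extend $(q,u)$ by Lemma \ref{lem:fusion}.

Take $k\in E$ above $\delta$ and above the top level of $p$. Extend $p$ to choose some $x$ at level $k$, and lock the levels of $q$ below $k$, obtaining a pad $r$. Strengthen the upper part of $p$ by the $\vec H$ of Lemma \ref{lem:prikry}. The second alternative of that lemma cannot occur. So the resulting condition forces each $\dot\tau_n$ into a fixed bounded set, and therefore bounds the whole sequence.

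(c) Apply the same argument to the values of the characteristic function of a bounded subset of $\kappa$, with the ideal $\{\emptyset,\{1\}\}$. The resulting condition forces that each value is decided by the part of $G$ below the level that was used. So every bounded subset of $\kappa$ in $W$ lies in $V[G^\beta]$ for all large $\beta<\kappa$. Now apply Lemma \ref{lem:bounded} to $\MM^{x_\beta}$.
\end{proof}

\begin{lemma}\label{lem:cardinals}
In $W$, GCH holds below $\kappa$, and $\kappa$ is the least inaccessible cardinal.
\end{lemma}
\begin{proof}
Fix $k<\kappa$. By Lemma \ref{lem:basic}(a), in $V[G^k]$ there are at most $\rho_k^+$ subsets of $\rho_k$ and at most $\rho_k^{++}$ subsets of $\rho_k^+$. By Lemma \ref{lem:local}, the same holds in $W$. By Cantor's theorem, $\rho_k^+$ and $\rho_k^{++}$ are therefore the first two cardinals of $W$ above $\rho_k$, and GCH holds in $W$ at $|\rho_k|$ and at $\rho_k^+$.

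The map $\bar F_k$ shows that $|\rho_{k+1}|=\rho_k^{++}$ in $W$. For limit $k$ we have $\mu_k=\sup_{i<k}\rho_i^{++}$ and $x_k=\bigcup_{i<k}x_i$, so $|\rho_k|=\mu_k$ in $W$. As $\rho_0=\omega$, every infinite cardinal of $W$ below $\kappa$ has the form $|\rho_k|$ or $\rho_k^+$. The uncountable limit cardinals among these are the $\mu_k$ for limit $k$, and they are singular already in $V$. Finally, $\kappa$ is regular by Lemma \ref{lem:local}.
\end{proof}

\section{Weak diamond at $\kappa$ in $W$}\label{sec:weak}
It remains to find the colouring.

\begin{lemma}\label{lem:coding}
Clause (2) of Theorem \ref{main} holds in $W$.
\end{lemma}
\begin{proof}
Let $C$ be the club of limit $k<\kappa$ with $\mu_k=k$. Let $k\in C$ and $\rho\in R_k$. A \emph{table} on $\rho$ is a function $\Delta\in V$ which assigns a map $\Delta(r,n)$, from a maximal antichain of $\MM^\rho$ into $2$, to each $k$-pad $r$ with entries in $\rho$ and each $n<k$. There are only $\rho$ such pads, and the antichains have size at most $\rho$. So a table belongs to $H(\rho^+)$, and can be coded in the usual way by a subset of $\rho$.

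We define $c$ in $W$. Let $k\in C$ and $\varepsilon\in2^k$, and put $y_i=\{\eta<k\mid\varepsilon(\langle i,\eta\rangle)=1\}$. A \emph{certificate} for $\varepsilon$ is a triple $(G',r,z)\in W$ with the following properties.
\begin{enumerate}
\item $G'$ is $\MM^{\rho_k}$-generic over $V$. Denote its sets by $x_i'$.
\item $r\in V$ is a $k$-pad with entries in $\rho_k$, and its shape $\ell$ satisfies $(k,\ell)\in\Lambda$.
\item $G'$ and $r$ yield the actual $\rho_i$ and $\bar F_i$ for all $i<k$.
\item $z\in V$, $z\subseteq\rho_k$, and $z^{x'_i}=y_i$ for $0<i<k$.
\item $(z)_k$ codes a table $\Delta$ on $\rho_k$.
\end{enumerate}
Its \emph{output} is the set of $n<k$ such that $\Delta(r,n)$ has value $1$ at the member of its domain which lies in $G'$. Let $c(\varepsilon)$ be the output of some certificate for $\varepsilon$ if there is one. In all other cases let $c(\varepsilon)=\emptyset$.

Now let $\langle S_k\subseteq k\mid k<\kappa\rangle\in W$. For $n<k<\kappa$, let $\dot\tau_{k,n}$ be a visible name for an element of $2$ whose value is $1$ exactly when $n\in S_k$. We describe how to extend an arbitrary condition $(p,q,u)$.

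First extend $(q,u)$ by Lemma \ref{lem:fusion}, with
\[
\TT_k=\{(\dot\tau_{j,n},\{\emptyset,\{1\}\})\mid n<j\le k\}.
\]
Let $E'$ be the club of those $k\in E\cap C$ which exceed the top level of $p$. Suppose $k\in E'$, $x\in\Omega_k$, and $r$ is a $k$-pad with entries in $x$. Let $\vec H^{x,r}$ be given by Lemma \ref{lem:prikry}. For each $n<k$, choose a maximal antichain of conditions $\bar p\in\MM^x$ such that
\begin{equation}\label{eq:decide}
(\bar p\cat(x,\emptyset)\cat\vec H^{x,r},\ q^r,\ u)\quad\text{decides }\dot\tau_{k,n}.
\end{equation}
We do this for all such $r$, whether or not $q^r\le q$. Recording the decisions and applying $\pi_x$, we get a table $\Delta_x$ on $\rho_x$. Let $z_x\subseteq\rho_x$ code it. The function $x\mapsto z_x$ represents a set $b_k\subseteq\kappa$ in the ultrapower by $U_k^\kappa$. By \L o\'s's theorem, $b_k^x=z_x$ for almost all $x$.

Assign distinct successor ordinals $\eta(b)$ to the sets $b\in\dom u$, so that $\eta(b)<\mu_j^+$ when $u(b)$ has start $j$. This is possible since $|B_j(u)|\le\mu_j$. Choose $\hat b\subseteq\kappa$ such that
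\[
(\hat b)_{\eta(b)}=b\ \text{ for }b\in\dom u,\qquad(\hat b)_k=b_k\ \text{ for }k\in E'.
\]
As $|\dom u|\le\kappa$, we may choose $(\hat b)_0$ so that $\hat b\notin\dom u$. Extend $u$ to $\hat u$ by giving $\hat b$ the patch $(1,\emptyset)$.

Finally, extend $p$ to $\hat p$ without changing its stem. For $k\in E'$, shrink $\dom H_k$ so that $(\hat b^x)_k=z_x$ for all $x$ in it; this is possible by \eqref{eq:sections}. For each $j$ above the top level of $p$, strengthen $H_j$ to a diagonal bound of the functions $H_j^{x,r}$ coming from the levels $k\in E'\cap j$.

By density, we may assume that $(\hat p,q,\hat u)\in G\times I\times J$. Then $X_{\hat b}(i)=\hat b^{x_i}$ for all $i>0$. Define $f\in2^\kappa$ in $W$ by letting $f(\langle i,\eta\rangle)=1$ exactly when $i>0$ and $\eta\in X_{\hat b}(i)$. The next claim completes the proof.

\begin{claim}
$c(f\res k)=S_k$ for every $k\in E'$.
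\end{claim}
\begin{proof}
Put $x=x_k$. For $\varepsilon=f\res k$ we have $y_i=\hat b^{x_i}$ for $0<i<k$. By Lemma \ref{lem:local}(a), the triple $(\pi_x[G^k],\pi_x(r_k),\hat b^x)$ lies in $W$, and it is a certificate. So it suffices to show that every certificate $(G',r,z)$ has output $S_k$.

Let $\ell$ be the shape of $r$, and let $d_{i,j}=e_{x_j}^{-1}\circ e_{x_i}$. By (3), $d^\ell_{i,k}=e_{x_i'}$ for $i<k$. By (2), $d^\ell_{i,i+1}=d_{i,i+1}$ for all but finitely many $i<k$. As $k$ is a limit, $e_{x_i'}=d_{i,k}$ for all large $i<k$. By (4), the sets $z$ and $\hat b^x$ agree on the ranges of these maps, and the ranges cover $\rho_k$. Thus $z=\hat b^x$, and the table of the certificate is $\Delta_x$.

Let $G^*$ be $e_x[G']$ below $k$, and let it agree with $G$ from level $k$ on. Let $I^*$ have the pad $r^*=e_x(r)$ below $k$, and let it agree with $I$ from level $k$ on. Since $|\MM^{\rho_k}|\le\rho_k^+$, Lemma \ref{lem:local}(c) gives $G'\in V[G^k]$. So by Lemma \ref{lem:basic}(c), $G^*\times I^*$ is generic over $V$, and it belongs to $V[G\times I]$. By (2) and (3), it gives the same $\rho_i$, $\bar F_i$ and $\Lambda$.

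Suppose $u(b)$ has start $j$ and $j\le i<k$. Then $\hat b^{x_i^*}=z^{x_i'}=y_i=\hat b^{x_i}$. Taking the section at $\eta(b)<\mu_i^+$ and using \eqref{eq:sections}, we get $b^{x_i^*}=b^{x_i}$. For $i\ge k$ we have $x_i^*=x_i$. So Lemma \ref{lem:twin} applies to $u$. It gives $J^*\ni u$ such that $G^*\times I^*\times J^*$ is generic and gives the same $Z$.

Let $n<k$, and let $\bar p$ be the member of $\dom\Delta_x(r,n)$ which lies in $G'$. By the choice of $\hat p$ and Lemma \ref{lem:recover},
\[
(e_x(\bar p)\cat(x,\emptyset)\cat\vec H^{x,r^*},\ q^{r^*},\ u)\in G^*\times I^*\times J^*.
\]
By \eqref{eq:decide}, this condition forces $\dot\tau_{k,n}=\Delta_x(r,n)(\bar p)$. As $\dot\tau_{k,n}$ is visible, this is also its value under $G\times I\times J$. Hence $n$ is in the output if and only if $n\in S_k$.
\end{proof}
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
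By Lemmas \ref{lem:cardinals} and \ref{lem:coding}, $W$ satisfies (1) and (2), except perhaps for GCH at and above $\kappa$. The forcing $\MM\times\PP\times\QQ$ has size $\kappa^+$. So $W$ is an extension of $V$ by a $\kappa^{++}$-c.c.\ algebra of size at most $\kappa^{++}$. Counting names, $W$ satisfies $2^\kappa\le\kappa^{++}$, and it satisfies GCH at all of its cardinals from $\kappa^+$ on.

If GCH fails at $\kappa$ in $W$, then $\kappa^+$ is preserved and $2^\kappa=\kappa^{++}$ there. In that case force over $W$ with $\Add(\kappa^+,1)$. This forcing has size $\kappa^{++}$, collapses $\kappa^{++}$ to $\kappa^+$, and adds no $\kappa$-sequences. So it yields GCH and preserves the other properties.

To see that $\Phi_\kappa$ fails, let $c_0(\varepsilon)=1$ if $0\in c(\varepsilon)$, and $c_0(\varepsilon)=0$ otherwise. Given $g\in2^\kappa$, let $S_\alpha=\{0\}$ if $\alpha>0$ and $g(\alpha)=0$, and let $S_\alpha=\emptyset$ otherwise. The function $f$ provided by (2) has $c_0(f\res\alpha)\ne g(\alpha)$ for club many $\alpha$.
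\end{proof}

The model $W$ contains $\langle x_i\mid i<k\rangle$ for every $k<\kappa$, and this sequence makes $k$ singular whenever $k=\mu_k$ is a limit. So even if we start with a larger $\kappa$, the construction does not give a Mahlo cardinal.

\begin{question}
Is GCH consistent with the failure of $\Diamond_\kappa$, or of $\Phi_\kappa$, at a Mahlo cardinal $\kappa$?
\end{question}

The problem of whether diamond can fail at a weakly compact cardinal \cite{golshani,bz2} also remains open, as does the following.

\begin{question}
What is the consistency strength of GCH together with the failure of diamond at an inaccessible cardinal?
\end{question}

\end{document}
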